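\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Hh}{\mathbb H}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{A proof of Norton's conjecture on replicable functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Norton conjectured that a replicable series $q^{-1}+\sum_{n\ge1}a_nq^n$ with integer coefficients is either of the form $q^{-1}+cq$ or the Hauptmodul of a genus-zero group of moonshine type. We prove this for formal series with arbitrary complex coefficients. No convergence, modularity, complete replicability or finite replication order is assumed. Outside the family $q^{-1}+cq$, the coefficients are automatically rational integers. By Cummins's enumeration of moonshine groups, there are therefore exactly $616$ replicable series outside that family. We also remove the integrality hypothesis from the Cummins--Gannon theorem on modular equations.
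\end{abstract}

\maketitle

\section{Introduction}

Let
\begin{equation}\label{eq:f}
f(q)=q^{-1}+\sum_{n\ge1}a_nq^n,\qquad a_n\in\C,
\end{equation}
be a formal series. Its $m$th Faber polynomial $\Phi_m$ is the unique polynomial with $\Phi_m(f(q))=q^{-m}+O(q)$. Its Grunsky coefficients $h_{m,n}$ are defined by
\begin{equation}\label{eq:grunsky}
\Phi_m(f(q))=q^{-m}+m\sum_{n\ge1}h_{m,n}q^n .
\end{equation}
Following Norton \cite{No}, $f$ is \emph{replicable} if $h_{m,n}$ depends only on $mn$ and $\gcd(m,n)$. Write $e(\tau)=e^{2\pi i\tau}$, $q=e(\tau)$ and $F(\tau)=f(e(\tau))$. Replicability is equivalent to the existence of $q$-series $F^{(a)}$ of the form \eqref{eq:f}, the \emph{replicates}, that satisfy the replication formulae of monstrous moonshine \cite{CN}:
\begin{equation}\label{eq:replication}
\Phi_n(F(\tau))=\sum_{ad=n}\ \sum_{0\le b<d}F^{(a)}\Bigl(\frac{a\tau+b}{d}\Bigr)\qquad(n\ge1).
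\end{equation}

We call the series $q^{-1}+cq$ with $c\in\C$ \emph{fictions}. They have $h_{m,n}=0$ for $m\ne n$, so they are all replicable. A discrete subgroup of $\PSL_2(\R)$ is of \emph{moonshine type} if it contains some $\Gamma_0(N)$ and its translations are exactly $\tau\mapsto\tau+k$ with $k\in\Z$. (We identify matrix groups with their images in $\PSL_2(\R)$.) If such a group has genus zero, its \emph{Hauptmodul} is the generator of its function field that has the form \eqref{eq:f}.

\medskip\noindent
\textbf{Norton's conjecture} \cite{No,CuN}. \emph{A replicable series with integer coefficients is a fiction or the Hauptmodul of a genus-zero group of moonshine type.}
\medskip

The conjecture is also stated with rational coefficients \cite[\S3.3]{Ga}.

\subsection*{Previous results}
Cummins and Norton \cite{CuN} proved the converse: the Hauptmodul of a genus-zero group of moonshine type is replicable if its coefficients are rational. Cummins \cite{Cu04} showed that there are exactly $616$ such Hauptmoduln with rational coefficients, all of them integral; see also \cite[\S2.2]{Ga}. Computer searches for replicable series \cite{ACMS,FMN} support the conjecture, but the resulting list was not proved to be complete \cite{MS}.

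In the direction of the conjecture, the known results need further hypotheses.
\begin{itemize}
\item Cummins \cite{Cu94} treated Laurent polynomials.
\item Martin \cite{Mar} proved modular invariance for completely replicable series that are $J$-final.
\item Kozlov \cite{Ko} showed that completely replicable series of finite order satisfy modular equations. Cummins and Gannon \cite{CG} showed that a series satisfying modular equations of all orders $n\equiv1\pmod M$ is a Hauptmodul if it has a symmetry other than an integer translation. If it has none, they showed that it is a fiction, provided its coefficients are algebraic integers.
\item Carnahan \cite{Ca} proved the genus-zero alternative for replicable series of finite order with algebraic integer coefficients.
\item Culf and Sebbar \cite{CS} showed that if a replicable function is holomorphic and $\Gamma_0(N)$-invariant, then $F^{(n)}$ is $\Gamma_0(N/(N,n))$-invariant. Saber and Sebbar \cite{SS} decided replicability for a class of projectively equivariant functions, and discuss the general conjecture as an open problem.
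\end{itemize}

\subsection*{New results}
For a prime $p$, consider the following special case of replicability:
\begin{equation}\tag{$\mathrm R_p$}
h_{pm,n}=h_{m,pn}\qquad\text{whenever }p\nmid mn .
\end{equation}

\begin{mainthm}\label{thm:A}
For a formal series \eqref{eq:f} with complex coefficients, the following are equivalent.
\begin{enumerate}
\item[(a)] $f$ is replicable.
\item[(b)] $f$ satisfies $(\mathrm R_p)$ for all but finitely many primes $p$.
\item[(c)] Either $f$ is a fiction, or $f$ has coefficients in $\Z$ and is the Hauptmodul of a genus-zero group of moonshine type.
\end{enumerate}
In particular, Norton's conjecture is true.
\end{mainthm}

Here (a)$\Rightarrow$(b) is trivial and (c)$\Rightarrow$(a) is the theorem of Cummins and Norton. The new implication is (b)$\Rightarrow$(c). We deduce it from a more general statement.

\begin{mainthm}\label{thm:B}
Let $M\ge1$. Suppose that $f$ is not a fiction and satisfies $(\mathrm R_p)$ for all but finitely many primes $p\equiv1\pmod M$. Then the $a_n$ are algebraic integers, $F$ is holomorphic on the upper half-plane $\Hh$, and $F$ is the Hauptmodul of a discrete genus-zero group $G$. This group contains $\Gamma_0(N)\cap\Gamma_1(M)$ with finite index for some $N$, and its stabilizer of $\infty$ is generated by $\tau\mapsto\tau+1$.
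\end{mainthm}

\begin{maincor}\label{cor:C}
Apart from the fictions, there are exactly $616$ replicable series over $\C$. Each of them has $J=j-744$ among its replicates.
\end{maincor}

The series $f$ satisfies a \emph{modular equation} of prime order $p$ if every symmetric polynomial in $F(p\tau)$ and the $F((\tau+b)/p)$, $0\le b<p$, is a polynomial in $F(\tau)$.

\begin{maincor}\label{cor:D}
Suppose that a formal series \eqref{eq:f} satisfies a modular equation of order $p$ for all but finitely many primes $p\equiv1\pmod M$. Then its coefficients are algebraic integers, and it is a fiction or a Hauptmodul as in Theorem~\ref{thm:B}. In particular, the integrality hypothesis in the Cummins--Gannon theorem is superfluous.
\end{maincor}

\subsection*{Method}
Culf and Sebbar \cite{CS} isolate the last term $F^{(n)}(n\tau)$ of \eqref{eq:replication}. This term inherits holomorphy and symmetry from the other terms, and it has the additional period $1/n$. They use this to pass information from $F$ to its replicates, and we use their idea to prove rationality of the coefficients in Theorem~\ref{thm:A}. For Theorem~\ref{thm:B}, we use $(\mathrm R_p)$ to remove the unknown replicate by taking differences. What remains is an identity in $F$ alone, which compares the scales $\tau$ and $p\tau$ (\S\ref{sec:elim}).

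This identity forces convergence on the unit disc, both over $\C$ and $\ell$-adically (\S\S\ref{sec:alg}--\ref{sec:conv}). Using it for two primes $p,r$ with $\lambda=p/r$ close to $1$, we show that the curve $F(\sigma)=F(\tau)$ is stable, up to translations, under $(\sigma,\tau)\mapsto(\lambda\sigma,\tau/\lambda)$. The $\ell$-adic form of this argument gives integrality (\S\ref{sec:int}). The complex form shows that each branch of the curve is the graph of a M\"obius transformation (\S\ref{sec:mob}). Comparing divisors then produces a congruence subgroup (\S\ref{sec:cong}).

Several other ideas have precedents. The recursion in Lemma~\ref{lem:local} is the one behind Norton's theorem that finitely many coefficients determine a replicable series \cite{No}. Deducing convergence from such recursions goes back to Mahler \cite{Mah}. The plan of turning local symmetries into global ones is that of \cite{CG}. The product identities below resemble the multiplicative symmetries of Borcherds products studied by Heim and Murase \cite{HM}.

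\section{Eliminating the replicate}\label{sec:elim}

\subsection*{Standing assumptions}
In \S\S\ref{sec:elim}--\ref{sec:cong}, $f$ satisfies the hypotheses of Theorem~\ref{thm:B}. In particular, \emph{$f$ is not a fiction}. Let $\PP$ be the set of odd primes $p\equiv1\pmod M$ for which $(\mathrm R_p)$ holds. The prime number theorem for arithmetic progressions gives:
\begin{enumerate}
\item[(P1)] the least $p\in\PP$ not dividing an integer $k\ge2$ is $O(\log k)$;
\item[(P2)] the ratio of consecutive elements of $\PP$ tends to $1$.
\end{enumerate}

Put $a_{-1}=1$, $a_0=0$ and $Z=\{n\ge-1:a_n\ne0\}$. Then
\begin{equation}\label{eq:support}
aZ\ne Z\qquad\text{for every real }a<0 .
\end{equation}
Indeed, $aZ=Z$ would make $Z$ bounded, hence finite. This forces $a=-1$ and $Z=\{\pm1\}$, so $f$ would be a fiction.

Define
\[
A(x,y)=\sum_{i,j\ge1}a_{i+j-1}x^iy^j,\qquad K(x,y)=1-A(x,y),
\]
so that
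\begin{equation}\label{eq:K}
f(x)-f(y)=(x^{-1}-y^{-1})K(x,y).
\end{equation}
We use the standard generating functions
\begin{equation}\label{eq:gen}
-\log\bigl(x(f(x)-X)\bigr)=\sum_{m\ge1}\Phi_m(X)\frac{x^m}{m},\qquad
-\log K(x,y)=\sum_{m,n\ge1}h_{m,n}x^my^n .
\end{equation}

\subsection*{The basic identities}
Let $\mu_n$ be the group of $n$th roots of unity. For a prime $p$, define weights $u_p$ on $\mu_{p^2}$ and $v_p$ on $\mu_p$ by
\[
u_p(\omega)=\begin{cases}p-1,&\omega\in\mu_p,\\-1,&\omega\notin\mu_p,\end{cases}
\qquad
v_p(\zeta)=\begin{cases}p-1,&\zeta=1,\\-1,&\zeta\ne1.\end{cases}
\]
For $j\in\Z$, the sum $\sum_\omega u_p(\omega)\omega^j$ equals $p^2$ if $p$ divides $j$ exactly once, and $0$ otherwise. The sum $\sum_\zeta v_p(\zeta)\zeta^j$ equals $p$ if $p\nmid j$, and $0$ otherwise. For distinct primes $p,r$, define $w_{p,r}$ on $\mu_{p^2r}$ by $w_{p,r}(\omega\zeta)=u_p(\omega)v_r(\zeta)$, where $\omega\in\mu_{p^2}$ and $\zeta\in\mu_r$.

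\begin{lem}\label{lem:identities}
Let $p,r\in\PP$ be distinct, and let $p\nmid m$. The following identities of formal series hold, with $\omega\in\mu_{p^2}$, $\zeta\in\mu_p$, $\xi\in\mu_{p^2r}$ and $\eta\in\mu_{pr^2}$:
\begin{align}
\sum_\omega u_p(\omega)\,\Phi_m(f(\omega q))&=\sum_\zeta v_p(\zeta)\,\Phi_{pm}(f(\zeta q^p)),\label{eq:add}\\
\prod_{\omega,\zeta}K(\omega x,\zeta y^p)^{u_p(\omega)v_p(\zeta)}&=\prod_{\omega,\zeta}K(\zeta x^p,\omega y)^{u_p(\omega)v_p(\zeta)},\label{eq:one}\\
\prod_{\xi,\eta}K(\xi x^r,\eta y^p)^{w_{p,r}(\xi)w_{r,p}(\eta)}&=\prod_{\xi,\eta}K(\eta x^p,\xi y^r)^{w_{p,r}(\xi)w_{r,p}(\eta)}.\label{eq:two}
\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:grunsky}, the two sides of \eqref{eq:add} are $p^2m\sum_{p\nmid n}h_{m,pn}q^{pn}$ and $p^2m\sum_{p\nmid n}h_{pm,n}q^{pn}$. Applying $-\log$ to the two sides of \eqref{eq:one} gives
\[
p^3\sum_{p\nmid ij}h_{pi,j}\,x^{pi}y^{pj}\qquad\text{and}\qquad p^3\sum_{p\nmid ij}h_{i,pj}\,x^{pi}y^{pj}.
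\]
So both identities follow from $(\mathrm R_p)$. Applying $-\log$ to the two sides of \eqref{eq:two} gives
\[
(pr)^3\sum_{(ij,pr)=1}h_{pi,rj}\,x^{pri}y^{prj}\qquad\text{and}\qquad (pr)^3\sum_{(ij,pr)=1}h_{ri,pj}\,x^{pri}y^{prj}.
\]
These agree because $h_{pi,rj}=h_{i,prj}=h_{ri,pj}$ by $(\mathrm R_p)$ and $(\mathrm R_r)$.
\end{proof}

\section{Recovering $f(q)$ from the series $f(\zeta q^p)$}\label{sec:alg}

This section is purely algebraic. Call a prime $p$ \emph{degenerate} if $\Phi_p(f(q))\in\C((q^p))$.

We use the following part of Ritt's second theorem \cite{Ri}. Suppose that $U_1\circ U=V_1\circ V$ for complex polynomials, where $\deg U=\deg V_1$ and $\deg V=\deg U_1$ are distinct primes. Then at least one of $U,V$ is obtained from a power $X^n$ or a Chebyshev polynomial $T_n$ by composing on both sides with polynomials of degree one.

\begin{lem}\label{lem:deg}
Only finitely many primes are degenerate.
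\end{lem}

\begin{proof}
Let $p\ne r$ be degenerate. The $p$ distinct series $f(\zeta q)$, $\zeta\in\mu_p$, are the roots of $\Phi_p(X)-\Phi_p(f)$. So every symmetric polynomial in them lies in $\C[\Phi_p(f)]$. Likewise $\prod_{\eta\in\mu_r}f(\eta q)=\pm(\Phi_r(f)-\Phi_r(0))$. Hence
\[
\prod_{\xi\in\mu_{pr}}f(\xi q)=\pm\prod_{\zeta\in\mu_p}\bigl(\Phi_r(f(\zeta q))-\Phi_r(0)\bigr)\in\C[\Phi_p(f)].
\]
By symmetry this product also lies in $\C[\Phi_r(f)]$. It has a pole of order $pr$, and $f$ is transcendental over $\C$. Thus $U_1\circ\Phi_p=V_1\circ\Phi_r$ with $\deg U_1=r$ and $\deg V_1=p$.

By Ritt's theorem, for some $n\in\{p,r\}$ the polynomial $\Phi_n$ is obtained from $X^n$ or $T_n$ as above. Since $\Phi_n$ is monic and has no $X^{n-1}$ term, it equals $D_n(X,c)$ plus a constant, for some $c\in\C$. Here $D_n$ is the Dickson polynomial, defined by $D_n(q^{-1}+cq,c)=q^{-n}+c^nq^n$.

Put $g=q^{-1}+cq$. Then $\Phi_n(f)-\Phi_n(g)$ has no pole. It also equals $(f-g)(nq^{1-n}+\cdots)$. So $f-g=O(q^{n-1})$, and $a_k=0$ for $2\le k\le\min(p,r)-2$. If there were infinitely many degenerate primes, $f$ would be a fiction.
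\end{proof}

For a prime $p$, let $L_p\subset\C((q))$ be the field generated over $\C$ by the series $f(\zeta q^p)$, $\zeta\in\mu_p$.

\begin{prop}\label{prop:rational}
If $p,r\in\PP$ are distinct and not degenerate, then $f(q)$ lies in the compositum $L_pL_r$.
\end{prop}

\begin{proof}
Let $\Omega$ be an algebraic closure of $\C((q))$. For any subfield $L\subset\Omega$, the fixed field of $\Aut(\Omega/L)$ is $L$. Write $f_\omega=f(\omega q)$; these series are distinct for distinct roots of unity $\omega$. It suffices to prove that
\begin{equation}\label{eq:claim}
\theta(f)\in\{f_\zeta:\zeta\in\mu_p\}\qquad\text{for all }\theta\in\Aut(\Omega/L_p).
\end{equation}
Indeed, the same then holds for $r$, and $\mu_p\cap\mu_r=\{1\}$.

Fix such a $\theta$. Divide the $f_\omega$, $\omega\in\mu_{p^2}$, into blocks $B_0,\dots,B_{p-1}$ according to the coset $\omega\mu_p$, with $f\in B_0$. The weight $u_p$ is $p-1$ on $B_0$ and $-1$ on the other blocks, and its total is zero. Put
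\[
Q(X)=\prod_{\omega\in\mu_{p^2}}\Bigl(\frac{X-\theta f_\omega}{X-f_\omega}\Bigr)^{u_p(\omega)}\in\Omega(X).
\]
We show that $\ord_zQ=0$ for all $z\in B_0$. This forces $B_0=\theta B_0$, which gives \eqref{eq:claim}. We may assume that $Q$ is not constant.

Let $x$ be a new variable. By \eqref{eq:gen},
\[
-\log Q(f(x))=\sum_{m\ge1}\frac{x^m}{m}\,(\theta-1)\Bigl(\sum_\omega u_p(\omega)\Phi_m(f_\omega)\Bigr).
\]
By \eqref{eq:add}, the inner sum lies in $L_p$ when $p\nmid m$, so those terms vanish. Hence $Q$ belongs to the field
\[
E=\{W\in\Omega(X):W(f(x))\in\Omega((x^p))\}.
\]

By L\"uroth's theorem, $E=\Omega(\rho)$ for some $\rho$. Choose $\rho$ with a pole at $X=\infty$ and such that $\rho(f(x))$ has leading coefficient $1$ and constant term $0$. These conditions determine $\rho$. Since $E$ is stable under the action of $\Aut(\Omega/\C)$ on coefficients, it follows that $\rho\in\C(X)$. The order of the pole of $\rho$ at $\infty$ is a positive multiple of $p$. If $\deg\rho=p$, then $\rho=\Phi_p$ and $p$ is degenerate. Therefore $\deg\rho>p$.

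Let $t(q)=\rho(f(q))\in\C((q^p))$, and let $Y=\rho^{-1}(t)\subset\Omega$. Since $t\notin\C$, it is not a critical value of $\rho$. So $|Y|=\deg\rho>p$. For the same reason, and because $Q$ is a rational function of $\rho$,
\begin{equation}\label{eq:constant}
\ord_zQ\ \text{ is the same for all }z\in Y.
\end{equation}
The function $\rho$ is constant on each $B_i$ and on each $\theta B_i$, and $B_0\subset Y$. The stabilizer of $t$ under the substitutions $q\mapsto\omega q$, $\omega\in\mu_{p^2}$, is $\mu_{p^2}$ or $\mu_p$.

In the first case, $Y$ contains all the $B_i$, and it either contains all the $\theta B_i$ or meets none of them. So $\sum_{z\in Y}\ord_zQ=0$.

In the second case, $\rho$ takes distinct values on the $B_i$, and hence also on the $\theta B_i$. Thus $Y$ meets no $B_i$ with $i\ne0$, and it meets at most one $\theta B_i$, which it then contains. Suppose that $\theta B_0\not\subset Y$. Then $\ord_zQ\le-(p-1)\le-2$ on $B_0$, while $\ord_zQ\in\{0,-1\}$ on the nonempty set $Y\setminus B_0$. This contradicts \eqref{eq:constant}. So $\theta B_0\subset Y$, and again $\sum_{z\in Y}\ord_zQ=0$.

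In both cases \eqref{eq:constant} gives $\ord_zQ=0$ on $Y$, and in particular on $B_0$.
\end{proof}

\section{Convergence on the unit disc}\label{sec:conv}

In this section $|\cdot|$ is either the usual absolute value on $\C$, or the pullback of the $\ell$-adic absolute value (with $|\ell|=1/\ell$) by a field isomorphism $\C\to\C_\ell$. In each case $\C$ is complete, and $|1/k|\le k$ for all integers $k\ge1$.

We use standard consequences of Weierstrass preparation over $\C_\ell$; see \cite[Ch.~6]{Ro}. A nonzero analytic function has finitely many zeros on a closed disc or closed annulus. A quotient of analytic functions on such a set is analytic there if it has no poles.

\begin{lem}\label{lem:local}
The series $qf(q)$ has positive radius of convergence.
\end{lem}

\begin{proof}
Let $k$ be large, and let $p$ be the least prime of $\PP$ not dividing $k$. Choose $1\le m<2p$ with $m\equiv k\pmod p$ and $m\not\equiv k\pmod{p^2}$. Then $k=m+pn$ with $p\nmid mn$. By (P1) there is $k_0$ such that, for $k\ge k_0$, we have $n\ge1$ and
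\begin{equation}\label{eq:reduce}
h_{m,pn}=h_{pm,n},\qquad pm+n\le2p^2+k/2\le3k/4 .
\end{equation}

Put $\varepsilon=1/128$. Choose $C$ so large that $C^{k/4}\ge2k^3$ for all $k\ge2$, and so that
\begin{equation}\label{eq:bound}
|a_{k-1}|\le\varepsilon C^kk^{-3}
\end{equation}
holds for $2\le k<k_0$. We prove \eqref{eq:bound} for all $k$ by induction. Let $k\ge k_0$, and assume it for all smaller values.

For $i,j\ge1$ put $b(i,j)=(i+j)^{-3}$. Then $\sum_{i,j}b(i,j)<1$. In any decomposition $(i,j)=(i_1,j_1)+(i_2,j_2)$, one summand has coordinate sum at least $(i+j)/2$. Hence the convolution satisfies $b*b\le16b$.

For $s\ge2$ and $i+j\le k$, the coefficient of $x^iy^j$ in $A^s$ involves only coefficients covered by the induction hypothesis. Its absolute value is therefore at most $\varepsilon\,8^{1-s}C^{i+j}b(i,j)$. Now $-\log K=\sum_{s\ge1}A^s/s$ and $\sum_{s\ge2}s\,8^{1-s}=15/49<1/2$. So
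\[
|h_{i,j}-a_{i+j-1}|\le\tfrac12\varepsilon C^{i+j}(i+j)^{-3}\qquad(i+j\le k).
\]
Applied to $(pm,n)$, this and the induction hypothesis give $|h_{pm,n}|\le\varepsilon C^{3k/4}$. Applied to $(m,pn)$, it gives with \eqref{eq:reduce}
\[
|a_{k-1}|\le\varepsilon C^{3k/4}+\tfrac12\varepsilon C^kk^{-3}\le\varepsilon C^kk^{-3}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:disc}
The series $f$ converges for $0<|q|<1$.
\end{prop}

\begin{proof}
Let $R>0$ be the radius of convergence of $qf(q)$, and suppose that $R<1$. Fix $R'\in|\C^\times|$ with $R<R'<R^{1/2}$. For every prime $p$, the series $f(\zeta q^p)$ converge for $0<|q|<R^{1/2}$. By Lemma~\ref{lem:deg} and Proposition~\ref{prop:rational}, $f$ is a quotient of two power series that converge for $|q|<R^{1/2}$. So $f$ is meromorphic on that disc, with finitely many poles in $|q|\le R'$. It has a pole $z$ with $0<|z|\le R'$, since otherwise $R\ge R'$.

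The groups $\mu_{p^2}$ intersect pairwise trivially. So we can choose $p\in\PP$ such that $\omega z$ is not a pole for any $\omega\in\mu_{p^2}\setminus\{1\}$. Take $m=1$ in \eqref{eq:add}. The left side has a pole at $z$ and the right side does not, a contradiction.
\end{proof}

Hence $K(x,y)$ converges for $|x|,|y|<1$.

\begin{lem}\label{lem:zeros}
Let $p,r\in\PP$ be distinct, let $|x|,|y|<1$, and suppose that $K(x^r,y^p)=0$. Then there are $\xi,\eta\in\mu_{p^2r^2}$ such that either
\begin{enumerate}
\item[(i)] $(\xi,\eta)\ne(1,1)$ and $K(\xi x^r,\eta y^p)=0$, or
\item[(ii)] $K(\xi x^p,\eta y^r)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In \eqref{eq:two}, move each factor with negative exponent to the other side. This gives an identity of convergent power series. The left side contains $K(x^r,y^p)$ with the positive exponent $(p-1)^2(r-1)^2$. So some factor on the right vanishes, and each such factor has the form (i) or (ii).
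\end{proof}

\section{Integrality}\label{sec:int}

\begin{prop}\label{prop:integral}
Every $a_n$ is an algebraic integer.
\end{prop}

\begin{proof}
If $a\in\C$ is not an algebraic integer, some embedding of $\Q(a)$ in some $\C_\ell$ sends $a$ outside the closed unit disc. Such an embedding extends to an isomorphism $\C\to\C_\ell$. So it suffices to fix a non-archimedean absolute value as in \S\ref{sec:conv} and to prove that $|a_n|\le1$ for all $n$. Suppose not.

\emph{Step 1: a branch of $K=0$.} By Proposition~\ref{prop:disc}, the minimum
\[
t_0=\min_{n\ge1,\ a_n\ne0}|a_n|^{-1/(n+1)}
\]
exists and lies in $(0,1)$. We have $1/f(x)=x(1+\sum_{j\ge1}c_jx^j)$ with $|c_j|\le t_0^{-j}$. The compositional inverse $\psi$ has the same form, with the same bounds. So $1/f$ and $\psi$ are mutually inverse bijections of the disc $|x|<t_0$, and they preserve absolute values.

For $t_0<t<1$ we have $\max_{n\ge1}|a_n|t^n>1/t_0>1/t$. On a compact range of $t$, only finitely many $n$ attain this maximum. So there are an open interval $I\subset(t_0,1)$ and an index $n\ge1$ such that $a_ny^n$ is strictly larger than every other term of $f(y)$ when $|y|\in I$. The function $\varphi(y)=\psi(1/f(y))$ is then analytic on the annulus $|y|\in I$. By \eqref{eq:K}, for $0<|x|<t_0$ and $|y|\in I$,
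\begin{equation}\label{eq:branch}
K(x,y)=0\iff x=\varphi(y),\qquad\text{and}\qquad|\varphi(y)|\,|y|^n=|a_n|^{-1}.
\end{equation}

\emph{Step 2: $\varphi$ is a monomial.} Suppose that the Laurent series of $\varphi$ has nonzero terms in two degrees $i\ne j$. Fix $t\in I\cap|\C^\times|$ and put $s=|a_n|^{-1}t^{-n}<t_0$. The equation $s^\lambda t^{n/\lambda}=st^n$ has at most two solutions $\lambda>0$. By (P2), we can choose distinct $p,r\in\PP$, neither dividing $i-j$, such that $\lambda=p/r$ satisfies
\begin{equation}\label{eq:lambda}
s^\lambda<t_0,\qquad t^{1/\lambda}\in I,\qquad s^\lambda t^{n/\lambda}\ne st^n=|a_n|^{-1}.
\end{equation}

Let $|z|=t$, and choose $x,y$ with $y^p=z$ and $x^r=\varphi(z)$. Then $K(x^r,y^p)=0$, so Lemma~\ref{lem:zeros} applies. Since $|x^p|=s^\lambda$ and $|y^r|=t^{1/\lambda}$, alternative (ii) is excluded by \eqref{eq:branch} and \eqref{eq:lambda}. So $\varphi(\eta z)=\xi\varphi(z)$ for some $\xi,\eta\in\mu_{p^2r^2}$ with $(\xi,\eta)\ne(1,1)$.

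One pair $(\xi,\eta)$ serves for infinitely many $z$ on the circle $|z|=t$. For that pair the relation holds identically, and so $\eta^i=\xi=\eta^j$. As $i-j$ is prime to $pr$, we get $\eta=\xi=1$, a contradiction.

\emph{Step 3.} By Step 2 and \eqref{eq:branch}, $\varphi(y)=cy^{-n}$ with $c\ne0$. Thus $f(y)=f(cy^{-n})$ on the annulus. Uniqueness of Laurent expansions gives $Z=-nZ$, contrary to \eqref{eq:support}.
\end{proof}

\section{Local symmetries are M\"obius transformations}\label{sec:mob}

From now on we use the usual absolute value. By Proposition~\ref{prop:disc}, $F$ is holomorphic on $\Hh$. Let
\[
G=\{\gamma\in\PSL_2(\R):F\circ\gamma=F\},
\]
and let $T\in G$ be $\tau\mapsto\tau+1$. The invariance group of any nonconstant holomorphic function on $\Hh$ is discrete: it is closed, and a one-parameter subgroup would make the function constant along a curve. So $G$ is discrete.

In the next two lemmas, $U\subset\Hh$ is an open disc and $\varphi:U\to\Hh$ is a holomorphic map with $F\circ\varphi=F$ on $U$. Such a map is not constant.

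\begin{lem}\label{lem:affine}
If $\varphi(\sigma)=a\sigma+b$ with $a,b\in\C$, then $a=1$ and $b\in\Z$.
\end{lem}

\begin{proof}
The identity $F(a\sigma+b)=F(\sigma)$ holds on the convex set $V=\{\sigma\in\Hh:a\sigma+b\in\Hh\}$.

If $a\notin\R$, then $V$ is a sector, and $F(\sigma+1/a)=F(\sigma)$ on a nonempty open set. Choose $\delta=\pm1/a$ with $\operatorname{Im}\delta>0$. Then $F(\sigma+\delta)=F(\sigma)$ on $\Hh$. This is impossible, since $F(\sigma)\to\infty$ as $\operatorname{Im}\sigma\to\infty$.

If $a<0$, then $V$ is a horizontal strip. On a horizontal line in $V$ we have $\sum a_ne(n\sigma)=\sum a_ne(nb)e(na\sigma)$, and both series converge absolutely. Such a series determines its frequencies, by taking mean values. So $Z=aZ$, contrary to \eqref{eq:support}.

If $a>0$, let $\operatorname{Im}\sigma\to\infty$. Comparing leading terms gives $a=1$ and $e(b)=1$.
\end{proof}

\begin{lem}\label{lem:mobius}
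If $\varphi$ is not affine, then $\varphi(\sigma)=\beta-c/(\sigma-\alpha)$ with $\alpha,\beta\in\R$ and $c>0$.
\end{lem}

\begin{proof}
Call $(\lambda,s,t)\in\R_{>0}\times\R^2$ \emph{admissible} if
\[
F(\lambda\sigma+s)=F(\lambda^{-1}\varphi(\sigma)+t)\qquad\text{for all }\sigma\in U .
\]
This is a closed condition, and it depends on $s$ and $t$ only modulo $\Z$.

\emph{Step 1: limits of admissible triples.} Suppose that admissible triples $P_k$ converge to $P=(1,s,t)$, with $P_k\ne P$. After passing to a subsequence, $(P_k-P)/\|P_k-P\|$ converges to a real unit vector $(\kappa_0,\kappa_1,\kappa_2)$. For fixed $\sigma$, the difference of the two sides above is a smooth function of the triple. It vanishes at $P$ and at every $P_k$, so its derivative at $P$ in this direction is zero:
\[
F'(\sigma+s)(\kappa_0\sigma+\kappa_1)=F'(\varphi(\sigma)+t)(\kappa_2-\kappa_0\varphi(\sigma)).
\]
Since $P$ is admissible, we also have $F'(\sigma+s)=F'(\varphi(\sigma)+t)\varphi'(\sigma)$. The function $F'(\varphi(\sigma)+t)$ is not identically zero, so
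\begin{equation}\label{eq:ode}
\frac{d}{d\sigma}\bigl((\kappa_0\sigma+\kappa_1)\varphi(\sigma)\bigr)=\kappa_2 .
\end{equation}
If $\kappa_0=0$, then $\kappa_1\ne0$ and $\varphi$ is affine. Hence $\kappa_0\ne0$.

It follows that the set $\Sigma=\{(s,t)\in(\R/\Z)^2:(1,s,t)\text{ is admissible}\}$ is finite. Otherwise compactness would give a sequence as above with $\kappa_0=0$.

\emph{Step 2: such a sequence exists.} Let $p,r\in\PP$ be distinct and so large that no nonzero element of $\Sigma$ has order dividing $p^2r^2$. Since $\varphi$ is not a translation, \eqref{eq:K} shows that $K(e(\sigma),e(\varphi(\sigma)))=0$ on $U$. Apply Lemma~\ref{lem:zeros} with $x=e(\sigma/r)$ and $y=e(\varphi(\sigma)/p)$. At each $\sigma\in U$, one of finitely many holomorphic functions vanishes. So one of them vanishes identically.

Alternative (i) would give a nonzero element of $\Sigma$ of order dividing $p^2r^2$. So (ii) holds identically, and $(p/r,s,t)$ is admissible for some $s,t\in[0,1]$. By (P2) and compactness, we obtain a sequence as in Step 1.

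Integrating \eqref{eq:ode} gives $(\sigma-\alpha)(\varphi(\sigma)-\beta)=-c$ for some $c\in\C$, where $\alpha=-\kappa_1/\kappa_0$ and $\beta=\kappa_2/\kappa_0$ are real. We have $c\ne0$ because $\varphi$ is not constant.

\emph{Step 3: $c>0$.} Regard $\varphi$ as a M\"obius transformation of the sphere. Then $\varphi^{-1}(\Hh)$ is a half-plane bounded by the line $\alpha+c\R$. The identity $F\circ\varphi=F$ holds on the convex set $V=\Hh\cap\varphi^{-1}(\Hh)$, which contains $U$. If $c<0$, then $V$ is empty, which is absurd.

Suppose that $c\notin\R$. Then $V$ is a sector with vertex $\alpha$. The line $\alpha+c\R$ meets $\Hh$ in an open ray, which $\varphi$ maps onto an open real half-line. This half-line contains a point $x_0\in\beta+\Z$. The function $F\circ\varphi^{-1}$ is holomorphic near $x_0$ and agrees with $F$ at nearby points of $\Hh$. So $F$ is bounded near $x_0$, and by periodicity it is bounded near $\beta$.

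Now let $\sigma\to\infty$ along a ray from $\alpha$ inside $V$. Then $\operatorname{Im}\sigma\to\infty$ and $\varphi(\sigma)\to\beta$, while $F(\varphi(\sigma))=F(\sigma)\to\infty$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:injective}
The stabilizer of $\infty$ in $G$ is $\langle T\rangle$, and $F$ induces an injective map $G\backslash\Hh\to\C$.
\end{prop}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:affine}. Suppose that $F(\sigma_0)=F(\tau_0)$ is not a critical value of $F$. Then there is a holomorphic $\varphi$ near $\sigma_0$ with $\varphi(\sigma_0)=\tau_0$ and $F\circ\varphi=F$. By Lemmas~\ref{lem:affine} and \ref{lem:mobius}, $\varphi\in\PSL_2(\R)$. By the identity theorem, $\varphi\in G$.

So the induced map takes each value outside a countable set at most once. It is an open map of Riemann surfaces, so it is injective.
\end{proof}

\section{The congruence subgroup}\label{sec:cong}

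Every element of $\PSL_2(\R)$ that moves $\infty$ can be written uniquely as $\sigma\mapsto\beta-c/(\sigma-\alpha)$ with $\alpha,\beta\in\R$ and $c>0$. Since $T\in G$, its membership in $G$ depends on $\alpha$ and $\beta$ only modulo $\Z$. For fixed $c$, let $S_c\subset(\R/\Z)^2$ be the set of pairs $(\alpha,\beta)$ that give elements of $G$. This set is finite, because $G$ is discrete.

\begin{lem}\label{lem:S}
Fix $c>0$. For all sufficiently large $p\in\PP$,
\begin{equation}\label{eq:S}
\{(p\alpha,\beta):(\alpha,\beta)\in S_c\}=\{(\alpha,p\beta):(\alpha,\beta)\in S_c\}.
\end{equation}
Moreover, $S_c\subset(\Q/\Z)^2$.
\end{lem}

\begin{proof}
Let $\chi$ be the indicator function of $S_c$. By \eqref{eq:K}, the order of vanishing of $K(e(\sigma),e(\tau))$ along the curve $(\sigma-\alpha)(\tau-\beta)=-c$ in $\Hh^2$ equals that of $F(\sigma)-F(\tau)$. Since $F'\not\equiv0$, this order is $\chi(\alpha,\beta)$.

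Fix $\alpha_0,\beta_0\in\R$. In \eqref{eq:one}, put $x=e(\sigma/p)$, $y=e(\tau/p)$, $\omega=e(s)$ and $\zeta=e(t)$, with $s\in p^{-2}\Z/\Z$ and $t\in p^{-1}\Z/\Z$. Comparing orders along the curve $(\sigma-\alpha_0)(\tau-\beta_0)=-pc$ gives
\[
\sum_{s,t}u_p(e(s))v_p(e(t))\,\chi\Bigl(\frac{\alpha_0}p+s,\ \beta_0+t\Bigr)
=\sum_{s,t}u_p(e(s))v_p(e(t))\,\chi\Bigl(\alpha_0+t,\ \frac{\beta_0}p+s\Bigr).
\]
Each side has at most $|S_c|$ nonzero terms. The weight is $(p-1)^2$ if $ps=t=0$ in $\R/\Z$. Otherwise it has absolute value at most $p-1$. Dividing by $(p-1)^2$, we see that the integers
\[
\#\{(\alpha,\beta)\in S_c:(p\alpha,\beta)=(\alpha_0,\beta_0)\},\qquad
\#\{(\alpha,\beta)\in S_c:(\alpha,p\beta)=(\alpha_0,\beta_0)\}
\]
differ by at most $2|S_c|/(p-1)$. So they are equal when $p>2|S_c|+1$. This proves \eqref{eq:S}.

By \eqref{eq:S}, multiplication by $p$ permutes each of the two coordinate projections of $S_c$. These sets are finite, so each of their elements is killed by $p^k-1$ for some $k\ge1$.
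\end{proof}

\begin{prop}\label{prop:cong}
Suppose that $f$ is not injective on $0<|q|<1$. Then $G$ contains $\Gamma_0(N)\cap\Gamma_1(M)$ with finite index for some $N$. Moreover, $G$ has genus zero and $F$ is its Hauptmodul.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:injective}, some $\gamma\in G$ moves $\infty$. So the orbit $G\infty$ is infinite, and it lies in $\mathbb P^1(\Q)$ by Lemma~\ref{lem:S}. Thus $\gamma$ maps three rational points to rational points, and it is represented by a rational matrix.

It follows that $\gamma T^k\gamma^{-1}=1+k\nu$ for a rational nilpotent matrix $\nu$. The lower-left entry of $\nu$ is nonzero because $\gamma\infty\ne\infty$. For a suitable integer $k$, we obtain an element of $G\cap\Gamma_1(M)$ whose lower-left entry $N$ is positive.

\emph{Claim. If $G$ contains one matrix of $\Gamma_1(M)$ with lower-left entry $L>0$, then it contains all of them.}

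Let $\sm abLd\in G\cap\Gamma_1(M)$ and $\sm{a'}{b'}L{d'}\in\Gamma_1(M)$. The first matrix acts by
\[
\sigma\longmapsto\frac aL-\frac{L^{-2}}{\sigma+d/L},
\]
so $(-d/L,a/L)\in S_c$ for $c=L^{-2}$. By Dirichlet's theorem there are arbitrarily large primes $p$ with $pd\equiv d'\pmod L$. They satisfy $pa'\equiv a\pmod L$. They also satisfy $p\equiv1\pmod M$, because $M\mid L$.

For such a large $p$, \eqref{eq:S} gives $(\alpha',\beta')\in S_c$ with
\[
\alpha'=-pd/L=-d'/L,\qquad p\beta'=a/L=pa'/L\qquad\text{in }\R/\Z .
\]
The coordinates of $S_c$, together with $1/L$, generate a finite subgroup of $\Q/\Z$. Multiplication by a large prime is injective on it. So $\beta'=a'/L$, and the second matrix lies in $G$. This proves the claim.

The claim with $L=N$ gives $\sm10N1\in G$. Hence $\sm10{kN}1\in G$ for all $k\ge1$. By the claim again, $G$ contains every matrix of $\Gamma_0(N)\cap\Gamma_1(M)$ with positive lower-left entry. The remaining elements of that group are inverses of these or integer translations. So $G\supset\Gamma_0(N)\cap\Gamma_1(M)$.

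The index is finite, because $G$ is discrete and the subgroup has finite covolume. Thus $G\backslash\Hh$ is a compact Riemann surface with finitely many points removed. The function $F$ is injective on it, so it has no essential singularity at a puncture. It therefore extends to a meromorphic function of degree one on the compact surface.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Propositions~\ref{prop:disc}, \ref{prop:integral}, \ref{prop:injective} and \ref{prop:cong}, it remains to show that $f$ is not injective on $0<|q|<1$.

Since $f$ is not a fiction, $a_n\ne0$ for some $n\ge2$. As $a_n$ is an algebraic integer, there is $\theta\in\Aut(\C)$ with $|\theta(a_n)|\ge1$. Let $f^\theta$ be obtained by applying $\theta$ to the coefficients of $f$. The relations $(\mathrm R_p)$ are polynomial equations over $\Q$ in the coefficients. So $f^\theta$ also satisfies the hypotheses of Theorem~\ref{thm:B}, and all the preceding results apply to it.

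Gronwall's area theorem \cite[Ch.~2]{Du} states that if $q^{-1}+\sum_{k\ge1}b_kq^k$ is holomorphic and injective on $0<|q|<1$, then $\sum k|b_k|^2\le1$. Since $n|\theta(a_n)|^2\ge2$, the function $f^\theta$ is not injective. By Proposition~\ref{prop:cong}, it is a modular function for a congruence subgroup. In particular it is algebraic over $\C(j)$.

The $q$-expansion of $j$ has rational coefficients. Applying $\theta^{-1}$, we get a nonzero polynomial $P$ with $P(F(\tau),j(\tau))=0$ on $\Hh$. Choose $\tau_0$ with $P(X,j(\tau_0))\not\equiv0$. Then $F$ takes finitely many values on the orbit $\mathrm{SL}_2(\Z)\tau_0$. This orbit is infinite modulo $\Z$, so $f$ is not injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
As noted in the introduction, only (b)$\Rightarrow$(c) needs proof. Let $f$ satisfy (b), and suppose it is not a fiction. By Theorem~\ref{thm:B} with $M=1$, it is the Hauptmodul of a genus-zero group of moonshine type containing some $\Gamma_0(N)$. Its coefficients lie in the ring $\mathcal O$ of all algebraic integers. We must show that they are rational.

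Let $p>N$ be a prime satisfying $(\mathrm R_p)$. As in \cite{CS}, we isolate the last term of the replication formula. Put
\begin{align*}
\Delta(\tau)&=\Phi_p(F(\tau))-F(p\tau)-\sum_{b=0}^{p-1}F\Bigl(\frac{\tau+b}p\Bigr)\\
&=p\sum_{n\ge1}(h_{p,n}-h_{1,pn})q^n-\sum_{n\ge1}a_nq^{pn}.
\end{align*}
The Hecke operator at $p\nmid N$ preserves $\Gamma_0(N)$-invariance, so $\Delta$ is $\Gamma_0(N)$-invariant. By $(\mathrm R_p)$, $\Delta$ is a series in $q^p$, so it is also invariant under $\tau\mapsto\tau+1/p$.

Shimizu's lemma \cite{Sh} states that if a discrete subgroup of $\mathrm{SL}_2(\R)$ contains $\sm1w01$ with $w\ne0$, then every nonzero lower-left entry $c$ in the group satisfies $|wc|\ge1$. Since $N/p<1$, the invariance group of $\Delta$ is not discrete. So $\Delta$ is constant, and its expansion shows that $\Delta=0$. That is,
\begin{equation}\label{eq:hecke}
\Phi_p(f(q))=f(q^p)+p\sum_{n\ge1}a_{pn}q^n .
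\end{equation}

The coefficients of $\Phi_p$ are universal integer polynomials in the $a_n$. By \eqref{eq:gen}, $\Phi_p(X)$ is the coefficient of $x^p$ in
\[
\sum_{k=1}^p\frac pk\Bigl(xX-\sum_{n\ge1}a_nx^{n+1}\Bigr)^k .
\]
Only the term $k=p$ survives modulo $p$, so $\Phi_p(X)\equiv X^p\pmod{p\mathcal O}$. Reducing \eqref{eq:hecke} gives $a_n^p\equiv a_n\pmod{p\mathcal O}$.

The same congruence holds for every conjugate of $a_n$. So the minimal polynomial of $a_n$ splits into linear factors over $\mathbb F_p$ for all large $p$. By the Chebotarev density theorem it has degree one. Hence $a_n\in\Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The count follows from Theorem~\ref{thm:A} and the enumeration in \cite{Cu04} quoted in the introduction. Each of these series is holomorphic on $\Hh$ and invariant under some $\Gamma_0(N)$. For a replicable series with these two properties, $F^{(N)}=J$ by \cite[Corollary~1.2]{CS}.
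\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Suppose that $f$ satisfies a modular equation of order $p$, and let $p\nmid m$. Then
\[
\Phi_m(F(p\tau))+\sum_{b=0}^{p-1}\Phi_m\Bigl(F\Bigl(\frac{\tau+b}p\Bigr)\Bigr)
\]
is a polynomial in $F(\tau)$ with expansion $q^{-pm}+O(q)$. So it equals $\Phi_{pm}(F(\tau))$. Comparing coefficients of $q^n$ with $p\nmid n$ gives $(\mathrm R_p)$.

If $f$ is not a fiction, Theorem~\ref{thm:B} now applies. If $f=q^{-1}+cq$, the case $m=1$ gives $c^p=c$, so $c$ is an algebraic integer.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACMS} D.~Alexander, C.~Cummins, J.~McKay and C.~Simons, \emph{Completely replicable functions}, in: Groups, Combinatorics and Geometry, London Math. Soc. Lecture Note Ser. 165, Cambridge Univ. Press, 1992, 87--98.

\bibitem{Ca} S.~Carnahan, \emph{Generalized moonshine I: Genus-zero functions}, Algebra Number Theory 4 (2010), 649--679.

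\bibitem{CN} J.~H. Conway and S.~P. Norton, \emph{Monstrous moonshine}, Bull. London Math. Soc. 11 (1979), 308--339.

\bibitem{CS} E.~Culf and A.~Sebbar, \emph{Replication descent and $J$-finality of replicable functions}, arXiv:2609.08243 (2026).

\bibitem{Cu94} C.~J. Cummins, \emph{Some comments on replicable functions}, in: Modern Trends in Lie Algebra Representation Theory, Queen's Papers in Pure and Appl. Math. 94 (1994), 48--55.

\bibitem{Cu04} C.~J. Cummins, \emph{Congruence subgroups of groups commensurable with $\mathrm{PSL}(2,\Z)$ of genus $0$ and $1$}, Experiment. Math. 13 (2004), 361--382.

\bibitem{CG} C.~J. Cummins and T.~Gannon, \emph{Modular equations and the genus zero property of moonshine functions}, Invent. Math. 129 (1997), 413--443.

\bibitem{CuN} C.~J. Cummins and S.~P. Norton, \emph{Rational Hauptmoduls are replicable}, Canad. J. Math. 47 (1995), 1201--1218.

\bibitem{Du} P.~L. Duren, \emph{Univalent Functions}, Springer, 1983.

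\bibitem{FMN} D.~Ford, J.~McKay and S.~P. Norton, \emph{More on replicable functions}, Comm. Algebra 22 (1994), 5175--5193.

\bibitem{Ga} T.~Gannon, \emph{Monstrous moonshine: the first twenty-five years}, Bull. London Math. Soc. 38 (2006), 1--33.

\bibitem{HM} B.~Heim and A.~Murase, \emph{A characterization of holomorphic Borcherds lifts by symmetries}, Int. Math. Res. Not. (2015).

\bibitem{Ko} D.~N. Kozlov, \emph{On completely replicable functions and extremal poset theory}, Master's thesis, Lund University, 1994.

\bibitem{Mah} K.~Mahler, \emph{On a class of non-linear functional equations connected with modular functions}, J. Austral. Math. Soc. Ser. A 22 (1976), 65--118.

\bibitem{Mar} Y.~Martin, \emph{On modular invariance of completely replicable functions}, in: Moonshine, the Monster, and Related Topics, Contemp. Math. 193 (1996), 263--286.

\bibitem{MS} J.~McKay and D.~Sevilla, \emph{Decomposing replicable functions}, arXiv:0803.3419 (2008).

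\bibitem{No} S.~P. Norton, \emph{More on moonshine}, in: Computational Group Theory, Academic Press, 1984, 185--193.

\bibitem{Ri} J.~F. Ritt, \emph{Prime and composite polynomials}, Trans. Amer. Math. Soc. 23 (1922), 51--66.

\bibitem{Ro} A.~M. Robert, \emph{A Course in $p$-adic Analysis}, Springer, 2000.

\bibitem{SS} H.~Saber and A.~Sebbar, \emph{Projective kernels and replicability in modular function theory}, arXiv:2609.12838 (2026).

\bibitem{Sh} H.~Shimizu, \emph{On discontinuous groups operating on the product of the upper half planes}, Ann. of Math. 77 (1963), 33--71.

\end{thebibliography}

\end{document}
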